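\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Constructing Quasiregular Maps with Prescribed Defects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rickman bounded the sum of the defects of a quasiregular map $\R^n\to\Sph^n$, and for $n=3$ he
showed that the defects obey no other restriction. We solve this inverse problem for all $n\geq4$:
every summable function $\Sph^n\to[0,1]$ is the defect function of a quasiregular map, with
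dilatation bounded in terms of $n$ and the sum. The main tool is an extension theorem for PL branched
covers, obtained from Witte's method of coloring a triangulation by the sheets of a cover.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Quasiregular maps are the branched covers of bounded distortion, and they carry much of the value
distribution theory of meromorphic functions into higher dimensions. Let $f:\R^n\to\Sph^n$ be
non-constant and $K$-quasiregular. Write $\nu(r,y)$ for the number of preimages of $y$ in the ball
$|x|\leq r$, counted with multiplicity, and $A(r)$ for the average of $\nu(r,\cdot)$ over $\Sph^n$.
In 1980 Rickman~\cite{R80} proved that $f$ omits only finitely many points. Later he sharpened this to
the \emph{defect relation}~\cite{Rbook,R95}: there is a set $E$ of finite logarithmic measure such that
\begin{equation}\label{eq:defect}
  \limsup_{r\to\infty,\ r\notin E}\ \sum_{j=1}^k\Bigl(1-\frac{\nu(r,a_j)}{A(r)}\Bigr)_+\leq C(n,K)
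\end{equation}
for all distinct points $a_1,\dots,a_k$.

The \emph{inverse problem} asks whether arbitrary defects with finite sum occur at arbitrarily given
points. Its classical model, Nevanlinna's inverse problem for meromorphic functions, was solved by
Drasin~\cite{Dr}. For $n=3$ Rickman first constructed maps omitting any finite number of
points~\cite{R85} and then solved the inverse problem~\cite{R95}. The first of these two results was
extended to all dimensions by Drasin~\& Pankka~\cite{DP}, which realizes finitely many defects equal
to~$1$. To our knowledge the inverse problem has remained open for every $n\geq4$. We solve it in all
these dimensions.

The key idea comes from Witte's work on simplicial branched covers~\cite{Wi}. He colors the vertices of
a triangulation by sheets of a cover which are unbranched there, and he removes conflicts by stellar
subdivisions of edges; on a $k$-face this needs only $k+1$ sheets. We use such colorings to cancel the
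orientation reversing part of a PL map against orientation preserving sheets. As a result, a branched
cover with given boundary values can be found by counting degrees, and this replaces the explicit
deformations of~\cite{R85,DP}.

Two further ideas are borrowed. Interlocking regions with a common fractal boundary, one for each
exceptional value, are the basic geometry of~\cite{R85,DP}, and our sponge is a variant of it. Surgery
along circles which doubly cover arcs is taken from Edmonds~\cite{Ed}; see also Hilden~\&
Montesinos~\cite{HM}. We prove the versions that we need.

\subsubsection*{Outline of the paper.}
The rest of this section fixes notation and recalls three elementary constructions. The main result is
Theorem~\ref{thm:main}, and its proof occupies Section~\ref{sec:constructing}. It relies on
Theorem~\ref{thm:ext}, a statement about PL maps only, which is proved independently in
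Section~\ref{sec:extending}.

\subsection{Basic notions and conventions.}
We refer to~\cite{Hu,RS} for PL topology and to~\cite{Rbook} for quasiregular maps. A continuous map
$f\in W^{1,n}_{\mathrm{loc}}$ is \emph{$K$-quasiregular} if $|Df|^n\leq K\det Df$ almost everywhere. We
write $\nu(f,B,y)$ for the number of preimages of $y$ in $B$, with multiplicity. All our quasiregular
maps are locally Lipschitz off a discrete set, and they are local diffeomorphisms on a dense open set.
Their dilatation may therefore be estimated piece by piece.

A PL map is \emph{non-degenerate} if it embeds each simplex of some triangulation. If source and target
are oriented and of equal dimension, a facet is then \emph{positive} or \emph{negative} according to
whether its orientation is preserved. The map is \emph{positive} if all facets are. A positive map of a
compact polyhedron is quasiregular, and hence open, on the interior. A \emph{block} is a compact
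polyhedron $W$ in an oriented PL $n$-manifold which is the closure of its connected interior. Its
frontier is denoted by $\partial W$. A block need not be a manifold.

The \emph{valence} of a triangulation is the largest number of facets at a vertex. The \emph{edgewise
subdivision} of order $j$ of a finite complex has mesh $O(1/j)$, and its valence is bounded in terms of
the dimension and the original valence~\cite{EG}.

\subsection{Flips, necks, and power maps.}
Let $f$ be a non-degenerate map into a sphere of the same dimension. To \emph{flip} a negative facet
$\sigma$ is to replace $f|_\sigma$ by a homeomorphism onto the closure of the complement of $f(\sigma)$,
with the same boundary values. Flipping all negative facets makes $f$ positive. Applied to the folding of
a barycentric subdivision onto a simplex $\Delta$, this gives the \emph{Alexander map}~\cite{Al}.

The double cover of a $k$-ball branched along an unknotted $(k-2)$-sphere in its interior is
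$\Sph^{k-1}\times[0,1]$. Suppose that a map sends two disjoint balls onto the same ball by orientation
preserving homeomorphisms. Replacing the two balls by this double cover is called \emph{joining them by a
neck}.

Let $Z=\partial[-1,1]^n$. It is PL homeomorphic to the double of an $(n-1)$-cube, that is, to
$\R^{n-1}/\Gamma$, where $\Gamma$ consists of the even products of reflections in the hyperplanes
$x_j\in\ZZ$. For an integer $D\geq2$ and the right sign, the map
$(x_1,\dots,x_{n-1})\mapsto(\pm Dx_{n-1},x_1,\dots,x_{n-2})$ induces a positive map $P:Z\to Z$ of degree
$D$. Put $\kappa=D^{1/(n-1)}$. The iterate $P^l$ stretches all directions by $\kappa^l$, up to a factor
independent of $l$. Hence the \emph{power maps}
\begin{equation}\label{eq:power}
  Z\times\R\to Z\times\R:\ (x,t)\mapsto(P^l(x),\kappa^lt+c)
\end{equation}
have dilatation bounded independently of $l$ and $c$; compare Mayer~\cite{Ma}.

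\subsection{Spheres with ends.}
Let $M_q$ be a closed cube in $\R^n$ minus $q-1$ open cubes whose closures are disjoint and lie in its
interior. All cubes are parallel to the axes, and each boundary component is identified with $Z$ by a
homothety. Any two choices of $M_q$ are PL homeomorphic respecting these identifications. Let
$b_1=\infty$, and let $b_2,\dots,b_q$ be the centers of the holes. The component of
$\Sph^n\setminus\Int M_q$ around $b_i$, with $b_i$ removed, is quasiconformally identified with
$Z\times[0,\infty)$ by logarithmic polar coordinates. We call it the $i$-th \emph{end}.

\section{Constructing Quasiregular Maps}\label{sec:constructing}

\begin{thm}\label{thm:main}
For all integers $n\geq4$ and $p\geq1$ there is a constant $K=K(n,p)$ with the following property. If
$\delta:\Sph^n\to[0,1]$ satisfies $\sum_y\delta(y)\leq p$, then there is a non-constant
$K$-quasiregular map $f:\R^n\to\Sph^n$ such that
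\[
  \lim_{r\to\infty}\frac{\nu(r,y)}{A(r)}=1-\delta(y)\qquad\text{for every }y\in\Sph^n.
\]
\end{thm}

The map $f$ arises from a periodic map by inserting many small \emph{bubbles} of rapidly growing degree.
On the side facing the origin, each bubble almost omits a bounded number of values and takes all others
equally often. We first state four lemmas and derive the theorem. The proofs of the lemmas follow
afterwards.

Set $q=\max\{p,2^n\}$. In this section the words \emph{uniform} and \emph{bounded}, and the constants
$C$, refer to bounds depending only on $n$ and $q$. Let $Q_0=[0,1]^n$, $Q^+=[-1,2]^n$, and
$e=(1,\dots,1)/\sqrt n$. A closed ball $B$ is \emph{admissible} if its center is $-\rho e$ with
$\rho\geq0$. We write its radius as $\rho+s(B)$. Thus $s(B)$ measures how far $B$ reaches beyond the
corner $0$ of $Q_0$.

\begin{lem}\label{lem:R}
There are integers $m,D\geq2$, a number $0<\theta<1$, and uniformly quasiregular maps
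$R_N:\Sph^n\to\Sph^n$, $N\geq2$, equal to the identity outside $Q^+$, with the following property. For
each admissible ball $B$ there is a number $\mu=\mu_N(B)\in[0,CD^N]$ such that
\begin{enumerate}
\item[(a)] $\mu\geq D^N/C$, if $s(B)\geq1/(5m)$ and $N\geq C$;
\item[(b)] $\nu(R_N,B,y)\leq C(\mu+N)$ for all $y$;
\item[(c)] $|\nu(R_N,B,y)-\mu|\leq C_y(\mu^\theta+N)$ for $y\notin\{b_1,\dots,b_q\}$, where $C_y$ may
  also depend on~$y$;
\item[(d)] $\nu(R_N,B,b_i)\leq C(\mu^\theta+N)$ for all $i$, if $s(B)\leq1/m$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:G}
Let $\lambda_N=1+\kappa+\dots+\kappa^{N-1}$. There are a positive map $u:Z\to Z$ and uniformly
quasiregular maps $G_N:\Sph^n\to\Sph^n$, $N\geq2$, such that $G_N^{-1}(b_i)=\{b_i\}$ for all $i$, and
$G_N$ maps each end into itself by $(x,t)\mapsto(P^{N-1}u(x),\kappa^{N-1}t+\lambda_N)$.
\end{lem}

\begin{lem}\label{lem:g}
For every set $S\subset\Sph^n$ with $1\leq|S|\leq q$ there is a uniformly quasiregular map
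$g_S:\Sph^n\to\Sph^n$ with $g_S^{-1}(S)=\{b_1,\dots,b_q\}$.
\end{lem}

Let $h:\R^n\to\Sph^n$ be the $\ZZ^n$-periodic Alexander map of the unit grid.

\begin{lem}\label{lem:insert}
For every such $S$ there is $w_S>0$ with the following property. Let $U$ be a cube made of $3^n$ cubes of
the unit grid, let $x_0$ lie in the central one, and let $\psi$ be an orientation preserving similarity
of ratio at most $w_S$ with $\psi(0)=x_0$. Then for each $N$ there is a uniformly quasiregular map
$U\to\Sph^n$ which equals $h$ on $\partial U$, equals $g_S\circ R_N\circ\psi^{-1}$ on $\psi(Q^+)$, and
takes each value at most $C+\deg g_S$ times elsewhere.
\end{lem}

We call this modification of $h$ a bubble of \emph{type} $S$ and \emph{depth} $N$ at $x_0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to find a uniformly quasiregular map $f$ and a function $\Phi$ with
\begin{equation}\label{eq:goal}
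  \nu(r,y)/\Phi(r)\to1-\delta(y)\ \text{ for all $y$},\qquad \sup_y\nu(r,y)=O(\Phi(r)).
\end{equation}
Indeed, $\delta$ has countable support, so $A/\Phi\to1$ by dominated convergence.

Let $\sigma=\sum\delta$. If $\sigma=0$, take $f=h$. If $0<\sigma<1$, choose $k$ with
$1\leq k^n\sigma\leq2^n$. Multiplication by $k$ on the double of the $n$-cube yields a uniformly
quasiregular map $F:\Sph^n\to\Sph^n$ of degree $k^n$. After a generic rotation, $\delta$ vanishes on its
branch values. Then $\delta\circ F$ has sum $k^n\sigma$, and if $f$ solves~\eqref{eq:goal} for
$\delta\circ F$, then $F\circ f$ solves it for $\delta$. So we may assume $1\leq\sigma\leq q$.

Partition $[0,\sigma)$ into half-open intervals $I_y$ of length $\delta(y)$. For $\xi$ uniformly
distributed in $[0,1)$, the set $\{y:I_y\cap(\xi+\ZZ)\neq\emptyset\}$ has between $1$ and $q$ elements.
It takes countably many values $S_l$, with probabilities $\pi_l$, and
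\[
  \sum_{l:\,y\in S_l}\pi_l=\delta(y).
\]
Write $g_l=g_{S_l}$ and $d_l=\deg g_l$. For large integers $t$ put
\[
  w_t=t^{-1/2},\qquad r_t=\frac{\sqrt t}{2m},\qquad
  c_{l,t}=\begin{cases}\lfloor\pi_lt^{1/4}/d_l\rfloor&\text{if }w_t\leq w_{S_l},\\
  0&\text{otherwise.}\end{cases}
\]
The weights $\pi_{l,t}=c_{l,t}d_lt^{-1/4}$ satisfy $\pi_{l,t}\leq\pi_l$, and they tend to $\pi_l$.

In \emph{round} $t$ we insert, for each $l$, exactly $c_{l,t}$ bubbles of type $S_l$ and depth $t^2$ at
points of the sphere $|x|=r_t$. The similarities have ratio $w_t$ and turn $e$ into the outer normal.
Up to round $t$ there are at most $t^{5/4}$ bubbles, whereas this sphere has area at least $t^{3/2}/C$.
So if we start with a large $t$, all cubes $U$ can be chosen disjoint. This defines a uniformly
quasiregular map $f$.

Let $r_{t+1}\leq r<r_{t+2}$ with $t$ large. For every bubble of round $\tau$, the preimage of the ball
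$|x|\leq r$ under $\psi$ is the same admissible ball $B_\tau$, and $s(B_\tau)=(r-r_\tau)/w_\tau$. We have
$s(B_t)\geq1/(5m)$, and $s(B_\tau)\leq1/m$ for all $\tau\geq t$. Put $\mu_\tau=\mu_{\tau^2}(B_\tau)$.
By~(a),
\[
  \Phi(r):=\sum_{\tau=t}^{2t}\tau^{1/4}\mu_\tau\geq D^{t^2}/C.
\]
Rounds $\tau>2t$ do not meet the ball $|x|\leq r$. By~(b), rounds $\tau<t$ contribute at most
$Ct^{5/4}D^{(t-1)^2}$ to $\nu(r,y)$. The contribution from outside the sets $\psi(Q^+)$ is at most
polynomial in $t$. Therefore, with an error independent of $y$,
\[
  \nu(r,y)=\sum_l\Biggl[\,\sum_{\tau=t}^{2t}\tau^{1/4}\,\frac{\pi_{l,\tau}}{d_l}
  \sum_{y'\in g_l^{-1}(y)}\nu(R_{\tau^2},B_\tau,y')\Biggr]+o(\Phi(r)),
\]
where the $d_l$ points $y'$ are listed with multiplicity. Moreover,
\[
  \sum_{\tau=t}^{2t}\tau^{1/4}(\mu_\tau^\theta+\tau^2)\leq Ct^2\Phi(r)^\theta+Ct^4=o(\Phi(r)).
\]
By~(b) the $l$-th bracket is at most $C\pi_l\Phi(r)$. Now fix $l$ and $y$. If $y\in S_l$, all $y'$ are
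among the $b_i$, and the bracket is $o(\Phi(r))$ by~(d). If $y\notin S_l$, none of them is, and the
bracket is $(\pi_l+o(1))\Phi(r)$ by~(c). Dominated convergence in $l$ gives~\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Lemmas~\ref{lem:R} and~\ref{lem:G}]
Both families come from one construction. We cut the domain into blocks of finitely many shapes,
prescribe boundary values with matching degrees, and apply Theorem~\ref{thm:ext}.

\smallskip\noindent\emph{Step 1: The sponge.}
Let $m$ be large in terms of $n$ and $q$. A cube of \emph{generation} $k$ is a closed cube of the grid
$m^{-k}\ZZ^n$. Its subcubes of the next generation are its \emph{cells}, indexed by $\{1,\dots,m\}^n$.
For $1\leq i\leq q$ the $i$-th \emph{cross} consists of the cells with at least $n-1$ indices equal to
$4i$. Its $2n$ cells at the boundary of the cube are its \emph{tips}. Its \emph{spare cells} are
$(4i+1+j,4i+1,4i,\dots,4i)$ for $1\leq j\leq2n$.

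The only \emph{survivor} of generation $0$ is $Q_0$. The cubes outside $Q_0$ get the label $1$ when we
construct $G_N$, and they stay blank when we construct $R_N$. For a survivor $Q$, the \emph{tunnel}
$T_i(Q)$ consists of
\begin{itemize}
\item the $i$-th cross without its tips,
\item those tips which face a neighbor of $Q$ that is a survivor or has label $i$, and
\item the first $j$ spare cells, where $j$ is the number of tips left out.
\end{itemize}
All cubes in $T_i(Q)$ get the label $i$. The cells in no tunnel are survivors, the \emph{children} of
$Q$. There are always
\[
  D=m^n-q(n(m-1)+1)>m^{n-1}
\]
of them. They include the corner cells, and since the tunnels are thin rods they are connected through
common facets.

A tunnel is a ball which meets $\partial Q$ only in the outer facets of its tips. By induction, the union
$\Omega_k^i$ of the cubes of generation $k$ with label $i$ is a PL manifold, disjoint from the blank
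cubes and from $\Omega_k^j$ for $j\neq i$. Put $\Sigma^i_k=\partial\Omega^i_k$. It is the union of the
\emph{patches} $\Sigma_i(Q)$, where $Q$ runs through the survivors of generation $k-1$, and $\Sigma_i(Q)$
consists of the facets of children of $Q$ which lie in $\Sigma_k^i$.

\smallskip\noindent\emph{Step 2: The blocks.}
We rebuild space with extra collars. Attach $\Sigma_1^i\times[-1,2]$ to $\Omega^i_1$ along
$\Sigma_1^i\times\{-1\}$. Then attach the tunnels of the survivors of generation $1$, then
$\Sigma_2^i\times[-1,2]$, and so on up to $\Sigma_N^i\times[-1,2]$. Finally glue in the survivors of
generation $N$ and the blank cubes. The interval factor of the $k$-th collar is scaled by $m^{-k}$.

The result is uniformly bi-Lipschitz to $\R^n$. To see this, note that $\Omega_k^i$ has finitely many
local shapes, from a list depending only on $n$. The collar theorem, applied cell by cell, gives a
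homeomorphism $\chi_k$ from $\Omega_k^i$ with its collar onto $\Omega_k^i$, with $\chi_k(x,2)=x$. Its
local bi-Lipschitz constant depends only on $n$, and it is the identity at distance more than $m^{-k}/4$
from $\Sigma_k^i$. The set $\chi_k(\Omega_k^i)$ has distance at least $c(n)m^{-k}$ from $\Sigma_k^i$, so
for $m>1/c(n)$ no later $\chi_j$ moves it. Hence in the composition of $\chi_1,\dots,\chi_N$ each point
is moved at most twice. We use this composition to identify the new space with $\R^n$.

Let $H_i$ be the open middle third of the central cell of $T_i(Q_0)$, except that for $G_N$ we put
$H_1=\Sph^n\setminus Q^+$. We take $M_q=Q^+\setminus(H_2\cup\dots\cup H_q)$. Apart from the holes $H_i$
and the blank cubes, space is tiled by three kinds of blocks.
\begin{itemize}
\item The \emph{top blocks} are $(\Omega_1^i\setminus H_i)\cup(\Sigma_i(Q_0)\times[-1,0])$.
\item For a survivor $Q$ of generation $k-1$, where $1\leq k\leq N-1$, the \emph{tunnel blocks} are
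\[
  W_i(Q)=(\Sigma_i(Q)\times[0,2])\ \cup\bigcup_{Q'\text{ child of }Q}
  \bigl(T_i(Q')\cup(\Sigma_i(Q')\times[-1,0])\bigr).
\]
\item For a survivor $Q$ of generation $N-1$, the \emph{core block} $W(Q)$ is the union of the children
  of $Q$ and the sets $\Sigma_i(Q)\times[0,2]$, $1\leq i\leq q$.
\end{itemize}
Their interiors are connected. For $W_i(Q)$ this holds because the tunnels of adjacent children are
joined at their tips, and each facet in $\Sigma_i(Q)\times\{2\}$ carries a tip. Up to homothety there are
finitely many blocks, independently of $N$.

The tunnel blocks with given $i$ and $k$ form a \emph{layer}. So do the core blocks, and so does each top
block. The \emph{interface} of a layer is the union of the intersections of its distinct blocks. For
$R_N$ we add $\partial Q_0$ to the interface of the core layer. Core blocks will be mapped to $M=M_q$.
All other blocks will be mapped to $M=Z\times[0,1]\cong M_2$, oriented like the $i$-th end.

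\smallskip\noindent\emph{Step 3: The boundary values.}
Fix a small $(n-1)$-simplex $\Delta\subset Z$ and a point $y_0\in Z\setminus(\Delta\cup P(\Delta))$. Let
$g:\Sigma_k^i\to Z$ be the Alexander map of the cubical complex $\Sigma_k^i$ with respect to $\Delta$. We
orient $\Sigma_k^i$ so that $(x,s)\mapsto(g(x),-s)$ is positive for the orientation of the $i$-th end.
The $(n-2)$-skeleton is mapped into $\Delta$, so each patch has a well defined, bounded degree over
$Z\setminus\Delta$.

We raise this degree to a large number $\Lambda$, the same for all patches. In a simplex of the patch
which is mapped onto $\Delta$, choose the required number of disjoint homothetic copies $\sigma$ of that
simplex, of relative size comparable to $1/\Lambda$. Join each $\sigma$ by a neck to $g(\sigma)$ in a new
copy of $Z$, which is mapped by the identity. This changes $g$ only inside $\sigma$ and adds one to the
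degree. As $\Delta\setminus\Int g(\sigma)$ has a triangulation of fixed combinatorial type, the new map
has on $\sigma$ a number of linear pieces which is bounded independently of $\Lambda$. Homothetic patches
are treated alike. In the same way we get a positive map $u:Z\to Z$ of degree $\Lambda$. We use it on
each $\partial H_i$, followed by a reflection in the one case ($R_N$ and $i=1$) where the orientation
requires it.

The tunnel block $W_i(Q)$ is mapped on its \emph{product collars} by
\[
  (x,s)\mapsto(Pg(x),1-s/3)\ \text{ on }\Sigma_i(Q)\times[0,1],\qquad
  (x,s)\mapsto(g(x),-s/3)\ \text{ on }\Sigma_i(Q')\times[-1,0].
\]
Over $y_0$ both sides have degree $D\Lambda$. For a top block we use the second formula, and the first
one with $u$ in place of $Pg$ on a collar of $\partial H_i$. For a core block we map
$\Sigma_i(Q)\times[0,1]$ by $g\times\mathrm{id}$ to a collar of the $i$-th boundary component of $M_q$.
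In these two cases all sides have degree $\Lambda$.

Let $\ell\subset M$ be a tree which joins the copies of $y_0$ in the boundary components and is a product
in the collars. Then $\Int M\setminus\ell$ is contractible. The interfaces meet the product collars over
the $(n-2)$-skeleta only, so there they miss $\ell$. Extend the map over the remaining cells of the
interfaces, in order of increasing dimension, by non-degenerate maps into $\Int M\setminus\ell$. Make the
same choice for homothetic cells with equal boundary values. Then the maps on these cells come from a
finite list, which depends neither on $N$ nor on $\Lambda$.

\smallskip\noindent\emph{Step 4: Filling the blocks.}
Let $W$ be a block, and let $W'$ be the block left after removing its product collars. The space $\Int M$
is homotopy equivalent to a wedge of $(n-1)$-spheres. So the only obstruction to a continuous extension
$W'\to\Int M$ is the class of the image of $\partial W'$ in $H_{n-1}(\Int M)$. This class is determined by
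its intersection numbers with the arcs of $\ell$ between two boundary components. These are differences
of the degrees found in Step~3, so they vanish.

We check the hypotheses of Theorem~\ref{thm:ext}, where $A$ is the union of $\partial W$ and the product
collars. Triangulate $(W,A)$ independently of $\Lambda$, and take the edgewise subdivision of order
$\Lambda$. Each of its simplices lies over boundedly many of the small simplices $\sigma$. Hence~(i) holds
with $b$ independent of $\Lambda$. The same is true for~(ii), which concerns only the interface. The
degree is at least $\Lambda$ on $\ell$. Any other point of $\Int M$ is reached from $\ell$ by a path with
boundedly many segments, which crosses the image of the interface a number of times bounded independently
of $\Lambda$. So~(iii) holds for all blocks if $\Lambda$ is large.

Fix such a $\Lambda$, and apply Theorem~\ref{thm:ext} once for each of the finitely many shapes with
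boundary values. Compose the map on a tunnel block between $\Sigma^i_k$ and $\Sigma^i_{k+1}$ with the
power map~\eqref{eq:power} for $l=N-k-1$ and $c=\lambda_l$, where $\lambda_0=0$, and regard it as a map to
the $i$-th end. For top blocks do the same with $l=N-1$. On $\Sigma_k^i\times\{0\}$ both adjacent layers
now give $(P^{N-k}g,\lambda_{N-k})$, so the maps fit together. Extend over the holes $H_i$ by the formula
in Lemma~\ref{lem:G}, with the reflection from Step~3 where it applies. The result is uniformly
quasiregular, and this proves Lemma~\ref{lem:G}.

For $R_N$ it remains to fill $Q^+\setminus Q_0$. Tile it by \emph{Whitney cubes}: start with its unit
cubes, and $N$ times replace each cube touching $Q_0$ by its cells. Use the identity outside $Q^+$, extend
cell by cell by non-degenerate maps to $\R^n$ from a finite list, and flip the negative facets.

\smallskip\noindent\emph{Step 5: Counting.}
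Put $\alpha=\log D/\log m>n-1$ and $\theta=(n-1)/\alpha$. Let $\mu$ be $\Lambda$ times the number of
survivors of generation $N-1$ contained in $B$. Let $s$ be the point of $[0,1]$ nearest to $s(B)$, and let
$z=sm^N$. The set $B\cap Q_0$ lies in $[0,s\sqrt n]^n$, and for $s>0$ it contains $[0,s/\sqrt n]^n$. The
corner cube of each generation survives, so
\[
  \mu\leq Cz^\alpha\qquad\text{and}\qquad z^\alpha\leq C(\mu+1).
\]
This proves~(a).

At most $C(1+sm^k)^{n-1}$ Whitney cubes of generation $k$ meet $B$. So any point has at most
$C(N+z^{n-1})\leq C(\mu^\theta+N)$ preimages in $B\setminus\Int Q_0$. The only preimage of $b_i$ in $Q_0$
is the center of $H_i$, and all its coordinates exceed $1/m$. This proves~(d).

At most $C(1+z)^\alpha$ core blocks meet $B$, and each has bounded multiplicity. A tunnel block between
$\Sigma^i_k$ and $\Sigma^i_{k+1}$ lies in $\Omega^i_{k+1}$, and hence at distance at least $m^{-k-1}$ from
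$\partial Q_0$. It can meet $B$ only if $s\geq m^{-k-1}$. In that case at most $C(sm^k)^\alpha$ blocks of
its layer meet $B$, each with multiplicity at most $CD^{N-k}$. Likewise the top blocks and the holes meet
$B$ only if $s\geq1/m$, and they have multiplicity at most $CD^N$. Every value is taken in at most two
layers, so~(b) follows.

For~(c) we may assume that $N$ is large in terms of $y$. Replace $y$ by a generic point $y'$, so close
that all preimages move by less than $m^{-N}$. Inside $Q_0$ the value $y'$ is taken in just one layer,
whose blocks have diameter at most $C_ym^{-N}$. Let $V$ be the union of the blocks of this layer whose
survivor $Q$ lies in $B$. By the degree computation in Step~4, the number of preimages of $y'$ in $V$ is
$\mu$, up to an error of at most $C_y$ for each interface cell in $\partial V$. These cells lie within
$C_ym^{-N}$ of $\partial B\cup\partial Q_0$. So do the blocks on which the counts in $V$ and in $B$ can
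differ. All of them also lie within $Cs+C_ym^{-N}$ of the origin. Their number is therefore at most
$C_y(1+z)^{n-1}$, and~(c) follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:g}]
Let $q'=|S|$. It suffices to pull $S$ back to one fixed set of $q'$ points. Indeed, consider the winding
map of degree $q-q'+1$ about an $(n-2)$-sphere through exactly $q'-1$ of $q'$ suitably placed points. It
pulls them back to $q$ points, and any two finite sets of equal size are related by a diffeomorphism. For
$q'\leq3$ a M\"obius map does the job, so let $q'\geq4$.

A \emph{model} consists of pieces $M_j$, $3\leq j\leq q'$, arranged along a rooted tree. The outer
boundary of each piece other than the root is joined to an inner boundary of its parent by a cylinder
$Z\times[0,L]$ with $L\geq1$. The remaining $q'$ boundary components are closed by ends, with marked
points at infinity.

We first show that $(\Sph^n,S)$ is uniformly quasiconformal to a model. Assume $\infty\in S$, put
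$S'=S\setminus\{\infty\}$, and use the maximum norm. Call a non-empty set $F\subset S'$ a \emph{cluster}
if $\dist(F,S'\setminus F)\geq10^3\diam F$. Clusters are nested or disjoint, and they include $S'$ and all
singletons. Let $F_1,\dots,F_j$ be the maximal proper subclusters of a cluster $F$ with $|F|\geq2$. Their
mutual distances are at least $\diam F/C$. Otherwise, let $x$ be an endpoint of a much shorter distance
$\varepsilon$. One of the annuli around $x$ with radii $10^{4k}\varepsilon$ and $10^{4k+4}\varepsilon$,
$0\leq k\leq q$, contains no point of $S'$ in its interior. It encloses a proper subcluster of $F$ which
meets two of the $F_i$, a contradiction.

Choose a point $x_F$ in each cluster. From the cube of radius $10\diam F$ around $x_F$ remove the cubes
of radius $\dist(F_i,S'\setminus F_i)/5$ around the $x_{F_i}$. Up to scale these regions range over a
compact family, so they are uniformly bi-Lipschitz to $M_{j+1}$, with homotheties on the boundary. The
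rest of the sphere consists of concentric cubical annuli, which become the cylinders and ends.

Now we use induction on the number of cylinders, which is less than $q$. If there is none, we are done. A
cylinder of bounded length can be absorbed, with its two pieces, into a single piece at bounded cost in
dilatation. Otherwise let $N\geq2$ be maximal such that $2\lambda_N+\kappa^{N-1}$ does not exceed the
length of the shortest cylinder. Form a second model by replacing each length $L$ by
$(L-2\lambda_N)/\kappa^{N-1}\geq1$. Its shortest cylinder has bounded length. Regard $M_j$ as $M_q$ with
$q-j$ holes filled in. Map the second model to the first by $G_N$ on each piece, and by the formula of
Lemma~\ref{lem:G} on each cylinder and end. By the choice of the new lengths, this formula gives the same
map from both sides of a cylinder. We obtain a uniformly quasiregular map under which each marked point
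has the corresponding marked point as its only preimage. Absorbing the shortest cylinder of the second
model completes the induction step.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:insert}]
Outside $Q^+$ we have $g_S\circ R_N=g_S$. Choose a point outside $[-2,3]^n$ and a point $x'$ in the central
cube of $U$ at which $g_S$ and $h$, respectively, are local diffeomorphisms with a common value $y$. After
a uniformly quasiconformal change of coordinates fixing $Q^+$ pointwise, the first point is $\infty$. In
conformal charts, replace both maps by their differentials very close to the two points. A cut-off at a
small enough scale at most doubles the dilatation.

The ball of small radius $\varepsilon$ around $y$ now lifts to two ellipsoids of bounded eccentricity.
Join them by a neck. Up to scale, the ellipsoids and the gluing maps range over a compact family. Hence
the connected sum of $U$ and $\Sph^n$ just formed is identified with $U$ by a uniformly quasiconformal
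map which is the identity away from $x'$ and equals $x\mapsto x'+wx$ on $Q^+$. Here $w$ is a fixed
multiple of $\varepsilon^2$, independent of $N$, so all small ratios occur. Finally apply a uniformly
bi-Lipschitz homeomorphism of $U$ which fixes $\partial U$ and is the required rigid motion near $x'$.
\end{proof}

Together with~\eqref{eq:defect}, Theorem~\ref{thm:main} characterizes the defect functions.

\begin{cor}
Let $n\geq4$ and $\delta:\Sph^n\to[0,1]$. There is a non-constant quasiregular map $\R^n\to\Sph^n$ with
$1-\nu(r,y)/A(r)\to\delta(y)$ for all $y$ if and only if $\sum_y\delta(y)<\infty$.
\end{cor}

\begin{rem}
By~\eqref{eq:defect} the constant $K(n,p)$ must tend to infinity with $p$. We do not determine its rate
of growth. For $\delta\neq0$ our maps have infinite order.
\end{rem}

\section{Extending Branched Covers}\label{sec:extending}

\noindent
Berstein~\& Edmonds~\cite{BE} showed how to extend branched covers from the boundary of a $3$-manifold,
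and Piergallini~\& Zuddas~\cite{PZ} obtained such a result in dimension four. In all dimensions,
Pankka~\& Wu~\cite{PW} construct branched covers of manifolds with boundary onto spheres with holes. In
the version we need, the boundary values are prescribed, and part of the boundary may be mapped into the
interior of the target.

\begin{thm}\label{thm:ext}
For $n\geq4$ and $b\geq1$ there is a number $\Lambda_0(n,b)$ with the following property. Let
$M\subset\R^n$ be a compact simply connected PL $n$-manifold, $W$ a triangulated block, and $f:W\to M$ a
continuous map with $f(\Int W)\subset\Int M$. Let $A\supset\partial W$ be a subcomplex which is a
neighborhood of $f^{-1}(\partial M)$. Assume that
\begin{enumerate}
\item[(i)] the valence is at most $b$, each simplex of $A$ can be subdivided into at most $b$ simplices on
  which $f$ is linear and injective, and $f$ is positive on the $n$-simplices of $A$;
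\item[(ii)] each point of $\Int M$ has at most $b$ preimages in $\partial W$;
\item[(iii)] $f$ has degree at least $\Lambda_0$ over each point of $\Int M\setminus f(\partial W)$.
\end{enumerate}
Then $f|_{\partial W}$ extends to a positive PL map $W\to M$.
\end{thm}

The proof has three parts. General position makes positive sheets abundant over every point. A coloring
then cancels the negative facets, at the price of adding handles to $W$. Finally the handles are removed.
Here \emph{adding a handle} means deleting two disjoint open balls from the interior and gluing their
boundaries compatibly with the orientation. For a non-degenerate map $f$, let $\#_+(y)$ be the number of
positive facets $\tau$ with $y\in\Int f(\tau)$, and let $\#_-(y)$ be the number of negative facets
$\sigma$ with $y\in f(\sigma)$.

\begin{proof}
By~(i) there is a subdivision on which $f|_A$ is linear, with valence bounded in terms of $n$ and $b$.
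Pass to a fine edgewise subdivision and then to its barycentric subdivision. The valence is at most some
$b'(n,b)$, and $\partial W$ is an induced subcomplex. Replace $f$ by its linear interpolation, and move
the images of the interior vertices slightly and generically. The new map $f$ is non-degenerate, and it
has the same boundary values and hence the same degrees.

Facets in $A$ remain positive, and all other facets are mapped into $\Int M$. Since the degree vanishes
outside $M$, the image still lies in $M$. An interior point mapped to $\partial M$ would be surrounded by
positive facets, and $f$ would be open there. So still $f(\Int W)\subset\Int M$.

Consider $n+1$ pairwise disjoint faces of dimension less than $n$, none of them in $\partial W$. Each has
a freely movable vertex. For the images of their relative interiors to pass through a given point is thus
a condition of co-dimension at least $n+1$, so generically they have no common point. Together with~(ii)
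and the valence bound, this shows that each $y\in\Int M$ lies in $f(\partial\sigma)$ for at most
$c=c(n,b)$ facets $\sigma$. Comparing $y$ with a generic point nearby, we get
$\#_+(y)-\#_-(y)\geq\Lambda_0-2c$. For $\Lambda_0=2c+n+4$ this reads
\begin{equation}\label{eq:surplus}
  \#_+(y)-\#_-(y)\geq n+4\qquad\text{for all }y\in\Int M.
\end{equation}
Lemmas~\ref{lem:cancel} and~\ref{lem:handles} below complete the proof.
\end{proof}

The first lemma is Witte's subdivision procedure~\cite[Theorem~3.1]{Wi}, applied face by face.

\begin{lem}\label{lem:color}
Let each face $\rho$ of a finite simplicial complex $T$ carry a list of at least $\dim\rho+1$ colors. Then
$T$ has a subdivision with a proper vertex coloring in which each vertex has a color from the list of the
smallest face of $T$ containing it.
\end{lem}

\begin{proof}
Suppose that the boundary of a $k$-face $\rho$ is already subdivided and colored, and name $k+1$ colors of
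its list $0,\dots,k$. Cone the boundary from an interior vertex of color $0$. For $i=0,\dots,k-1$ in turn,
stellarly subdivide all edges with both ends of color $i$, and give the new vertices the color $i+1$. Such
an edge has an interior endpoint, so $\partial\rho$ is not changed. After stage $i$ no edge has two ends
of the same color $j\leq i$.

Throughout, a $k$-simplex with an interior vertex of color $j$ shows all the colors $0,\dots,j$. Indeed,
both halves of a subdivided simplex keep all its colors and gain the color $i+1$. At the end, a conflicting
edge would have color $k$, and a $k$-simplex containing it would have $k+2$ vertices.
\end{proof}

Call a point \emph{regular} for a map if it is an interior point at which the map is a local
homeomorphism.

\begin{lem}\label{lem:cancel}
Let $f:W\to M$ be non-degenerate and satisfy~\eqref{eq:surplus}. Assume that it maps $\Int W$ and all
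negative facets into $\Int M$. Then $f|_{\partial W}$ extends to a positive map $g:X\to M$, where $X$ is
$W$ with handles added. Moreover $g(\Int X)\subset\Int M$, and each point of $\Int M$ has at least four
regular preimages.
\end{lem}

\begin{proof}
Let $\sigma_1,\sigma_2,\dots$ be the negative facets. We construct triangulations $K_j$ of $f(\sigma_j)$,
and we color each vertex $v$ of $K_j$ by a positive facet $\tau(v)$. Let $D(v)$ be the dual cell of $v$,
that is, its closed star in the barycentric subdivision of $K_j$. We require that
$D(v)\subset\Int f(\tau(v))$, and that the lifts of the cells $D(v)$ to the facets $\tau(v)$ are pairwise
disjoint, for all $j$ together.

Let $e_j(y)$ be the number of dual cells of $K_1,\dots,K_j$ containing $y$, minus the number of
$i\leq j$ with $y\in f(\sigma_i)$. We also require
\begin{equation}\label{eq:excess}
  \dim\{y:e_j(y)\geq a\}\leq n-a\qquad\text{for all }a\geq1,
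\end{equation}
where a set of negative dimension is empty.

Assume that this is done for $j-1$. Triangulate $f(\sigma_j)$ by a complex $T$ in which the images of all
faces of $W$, and all earlier dual cells, cut out subcomplexes. Call a positive facet $\tau$ \emph{free} at
$y$ if $y$ lies in $\Int f(\tau)$ but in no earlier dual cell of color $\tau$. This is an open condition,
and it is constant on the open faces of $T$. On an open $k$-face we have $e_{j-1}\leq n-k$
by~\eqref{eq:excess}. So the number of free facets there is at least
\[
  \#_+-(\#_--1)-e_{j-1}\geq k+1.
\]
Apply Lemma~\ref{lem:color} to the lists of free facets, and call the result $K_j$. By openness $\tau(v)$
is free on the open star of $v$, which contains $D(v)$. Two dual cells of $K_j$ meet only if their
vertices are adjacent, and then their colors differ. So all lifts are disjoint. The points of a $k$-face
of $T$ which lie in at least $a+1$ dual cells of $K_j$ form a set of dimension at most $k-a$.
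Hence~\eqref{eq:excess} persists, and the induction is complete.

In the end each $y$ lies in at most $\#_-(y)+n$ dual cells. By~\eqref{eq:surplus} it has at least four
preimages which are interior to positive facets and outside all lifts. Choose regular neighborhoods $E(v)$
of the balls $D(v)$ in $\R^n$. By compactness we can take them so thin that their lifts
$E'(v)\subset\Int\tau(v)$ exist, are disjoint, and still leave four such preimages.

Let $D^-(v)\subset\sigma_j$ be the preimage of $D(v)$, and let $B(v)\subset\Int D^-(v)$ be the ball left
after removing a collar. Define $g$ on the shell $D^-(v)\setminus\Int B(v)$ as a PL homeomorphism onto
$E(v)\setminus\Int D(v)$ which agrees with $f$ on $\partial D^-(v)$. The shell is sent to the side of
$\partial D(v)$ opposite to the one used by $f$, so $g$ preserves orientation on it. Delete the interiors
of all $B(v)$ and $E'(v)$, and put $g=f$ off the shells. Both $\partial B(v)$ and $\partial E'(v)$ are
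mapped homeomorphically onto $\partial E(v)$, and we glue them accordingly. This adds one handle for each
$v$ and yields $g:X\to M$.
\end{proof}

\begin{lem}\label{lem:handles}
Let $n\geq4$, let $M$ be simply connected, and let $g:X\to M$ be as in Lemma~\ref{lem:cancel}. Then
$g|_{\partial W}$ extends to a positive map $W\to M$.
\end{lem}

\begin{proof}
Triangulate so that $g$ is simplicial. Join any two facets with the same image by a neck, over small
disjoint balls in the interior of that image. This adds further handles, and we call the result
$g:X'\to M$. Let $\mathcal G$ be the graph whose nodes are the facets of $X$, with a \emph{horizontal} edge
for each interior ridge and a \emph{vertical} edge for each neck. Then $\pi_1(\mathcal G)$ maps onto
$\pi=\pi_1(\Int X')$. Each facet of $M$ has at least four nodes over it, and each interior ridge at least
four horizontal edges.

Place two tokens on distinct nodes over the same facet. In one move, either one token follows a vertical
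edge to an unoccupied node, or both follow horizontal edges over the same ridge. A sequence of moves is
realized by a path in $\Int M$ with two lifts which consist of regular points and are distinct at all
times. For a vertical move the path encircles the branch sphere of the neck.

Sequences returning to the initial position define a subgroup of $\pi\times\pi$. Its first projection is
onto. Indeed, the first token can follow any edge path, if before each step the second token moves
vertically out of the way or next to a parallel horizontal edge. Therefore
\[
  H=\{a\in\pi:(a,1)\text{ is realized}\}
\]
is a normal subgroup of $\pi$.

We claim that $H=\pi$. The class of a vertical triangle lies in $H$, as the second token can wait on a
fourth node. So does the class of a square made of two horizontal edges over the same ridge and two
vertical edges, as the second token can go back and forth along a third horizontal edge. Killing these
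triangles and squares turns $\pi_1(\mathcal G)$ into the fundamental group of the dual graph of $M$. Since
$M$ is simply connected, the latter is normally generated by the loops around interior faces of
co-dimension~$2$. Each such face has a regular lift, and around it the loop lifts to a loop which is
contractible in $\Int X'$. This proves the claim.

Choose disjoint circles $c_j\subset\Int X'$, one for each handle, such that $c_j$ runs once over the
$j$-th handle and over no other. Surgery on them, with any framings, gives back $W$. For each $j$ realize
$([c_j],1)$ by a closed path in $\Int M$. Prolong it at both ends, along parallel arcs, to two points of
the branch sphere of the neck between the initial nodes. By general position we get disjoint embedded arcs
$\alpha_j$. The two lifts of $\alpha_j$ meet exactly in their endpoints, and they form a circle $c_j'$
freely homotopic to $c_j$. As $n\geq4$, an ambient isotopy with compact support in $\Int X'$ carries the
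$c_j$ to the $c'_j$. So surgery on the $c_j'$ also gives $W$.

It remains to carry $g$ through these surgeries. Let $V$ be a thin regular neighborhood of $\alpha_j$. The
component of $g^{-1}(V)$ around $c_j'$ is the double cover of the ball $V$ branched along two parallel
trivial $(n-2)$-discs. That is, it is $\Sph^1\times\Ball^{n-1}$, and $g$ is the quotient by the involution
which reflects one coordinate in each factor. The same involution acts on $\Ball^2\times\Sph^{n-2}$. There
the quotient map is the product of an interval with the neck $[-1,1]\times\Sph^{n-2}\to\Ball^{n-1}$. So the
quotient is an $n$-ball with boundary $\partial V$, and we identify it with $V$ by coning. Thus $g$
extends to a positive map on the surgered block, which is $W$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} J.~W. Alexander, \emph{Note on Riemann spaces}, Bull. Amer. Math. Soc. 26 (1920), 370--372.

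\bibitem{BE} I.~Berstein and A.~L. Edmonds, \emph{On the construction of branched coverings of
low-dimensional manifolds}, Trans. Amer. Math. Soc. 247 (1979), 87--124.

\bibitem{Dr} D.~Drasin, \emph{The inverse problem of the Nevanlinna theory}, Acta Math. 138 (1977),
83--151.

\bibitem{DP} D.~Drasin and P.~Pankka, \emph{Sharpness of Rickman's Picard theorem in all dimensions},
Acta Math. 214 (2015), 209--306.

\bibitem{EG} H.~Edelsbrunner and D.~R. Grayson, \emph{Edgewise subdivision of a simplex}, Discrete
Comput. Geom. 24 (2000), 707--719.

\bibitem{Ed} A.~L. Edmonds, \emph{Extending a branched covering over a handle}, Pacific J. Math. 79
(1978), 363--369.

\bibitem{HM} H.~M. Hilden and J.~M. Montesinos, \emph{Lifting surgeries to branched covering spaces},
Trans. Amer. Math. Soc. 259 (1980), 157--165.

\bibitem{Hu} J.~F.~P. Hudson, \emph{Piecewise Linear Topology}, Benjamin, 1969.

\bibitem{Ma} V.~Mayer, \emph{Uniformly quasiregular mappings of Latt\`es type}, Conform. Geom. Dyn. 1
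(1997), 104--111.

\bibitem{PW} P.~Pankka and J.-M. Wu, \emph{Quasiregular cobordism theorem}, arXiv:1904.09095.

\bibitem{PZ} R.~Piergallini and D.~Zuddas, \emph{On branched covering representation of 4-manifolds},
J. London Math. Soc. 100 (2019), 1--16.

\bibitem{R80} S.~Rickman, \emph{On the number of omitted values of entire quasiregular mappings},
J. Analyse Math. 37 (1980), 100--117.

\bibitem{R85} S.~Rickman, \emph{The analogue of Picard's theorem for quasiregular mappings in dimension
three}, Acta Math. 154 (1985), 195--242.

\bibitem{Rbook} S.~Rickman, \emph{Quasiregular Mappings}, Springer, 1993.

\bibitem{R95} S.~Rickman, \emph{Defect relation and its realization for quasiregular mappings}, Ann.
Acad. Sci. Fenn. Ser. A I Math. 20 (1995), 207--243.

\bibitem{RS} C.~P. Rourke and B.~J. Sanderson, \emph{Introduction to Piecewise-Linear Topology},
Springer, 1972.

\bibitem{Wi} N.~Witte, \emph{Constructing simplicial branched covers}, arXiv:0707.1411.

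\end{thebibliography}

\end{document}
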